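\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Qset}{\mathbb{Q}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{Mahler measures and the shape of Newton polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Mahler measure of an irreducible integer polynomial in several variables restricts the shape of its Newton polytope, uniformly in the degree and in the number of variables. In every plane projection of the polytope, the entropy of the edge lengths is bounded by a power of the measure. Consequently, a single edge accounts for a fixed proportion of the degree, and the measure is large for almost every Newton polygon. The proof reads the regulator formula for the Mahler measure as an arithmetic intersection number and applies the Hodge index theorem. We also give applications to generalized Mahler measures and to multiples with small coefficients.
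\end{abstract}

\section{Introduction}

For a nonzero Laurent polynomial $P\in\Cset[x_1^{\pm1},\dots,x_n^{\pm1}]$, the logarithmic Mahler measure is the mean of $\log|P|$ on the unit torus,
\[
m(P)=\frac{1}{(2\pi)^n}\int_{[0,2\pi]^n}\log|P(\e^{\ii\theta_1},\dots,\e^{\ii\theta_n})|\dd\theta_1\cdots\dd\theta_n ,
\]
and we write $M(P)=\e^{m(P)}$.

Formulas such as Smyth's $m(1+x+y+z)=\frac{7}{2\pi^2}\zeta(3)$ were explained by Deninger \cite{D} in terms of regulators. In two variables his relation is
\begin{equation}\label{eq:den}
m(P)=m(P^*)-\frac{1}{2\pi}\int_\Gamma\big(\log|x_1|\dd\arg x_2-\log|x_2|\dd\arg x_1\big),
\end{equation}
where $P^*$ is the leading coefficient in $x_2$ and $\Gamma=\{P=0,\ |x_1|=1,\ |x_2|\geq1\}$. Rodriguez-Villegas \cite{RV} and Lal\'{\i}n \cite{L} evaluated integrals of this kind for many polynomials. Later developments include \cite{T,GT}.

The first of these formulas arose from a question about all integer polynomials at once. Boyd \cite{B2} conjectured that their measures form a closed set. A natural explanation would be that every polynomial of bounded measure divides a polynomial with boundedly many terms; compare Smyth \cite{S}. In that case the Newton polygon of a two-variable polynomial of bounded measure would have boundedly many edges, apart from those contributed by factors $f(x^\gamma)$ in a single monomial $x^\gamma=x_1^{\gamma_1}\cdots x_n^{\gamma_n}$.

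For $m(P)=0$ this is contained in the Kronecker theorem of Boyd, Lawton and Smyth (see \cite{B1}), by which $P$ is a product of such factors. We know of no earlier result that restricts the shape of the polygon when $m(P)$ is only assumed to be bounded. The lower bounds of Dobrowolski \cite{Do} and of Amoroso and David \cite{AD} tend to zero as the degree grows, so they give no information in that range.

In this work we prove such a restriction. Call a Laurent polynomial \emph{one-dimensional} if its Newton polytope is a segment, that is, if it is a monomial times some $f(x^\gamma)$ with at least two terms. For a convex polygon $\Delta\subset\Rset^2$ with nonempty interior, let $|\cdot|_\Delta$ be the norm whose unit ball is $\Delta-\Delta$. We define the \emph{entropy} of $\Delta$ by
\[
\HH(\Delta)=\sum_e|e|_\Delta\log\frac{1}{|e|_\Delta},
\]
where $e$ runs over the edge vectors. This is an affine invariant. It vanishes for triangles and parallelograms, and has order $\log k$ for a regular $k$-gon with $k$ large. One always has $|e|_\Delta\leq1$ and $2\leq\sum_e|e|_\Delta\leq5$. Throughout, $c$ and $C$ denote positive absolute constants, not always the same.

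\begin{thm}\label{thm:main}
Let $P\in\Zset[x_1^{\pm1},\dots,x_n^{\pm1}]$ be nonzero, with no one-dimensional factor. If a polygon $\Delta$ is the image of the Newton polytope of $P$ under a linear map $\Rset^n\to\Rset^2$, then
\[
\HH(\Delta)\leq C\,M(P)^C .
\]
\end{thm}

The edges with $|e|_\Delta\leq\delta$ have total length at most $\HH(\Delta)/\log(1/\delta)$. Hence all but a proportion $\epsilon$ of the perimeter lies on a number of edges that is bounded in terms of $\epsilon$ and $m(P)$ alone. This is the expected statement up to an arbitrarily small part of the perimeter. We do not bound the number of the remaining edges, and we do not prove Boyd's conjecture.

One consequence is a form of Kronecker's theorem that holds for every value of the measure. By $\deg_{x_j}$ we mean the difference between the largest and the smallest exponent of $x_j$.

\begin{cor}\label{cor:kron}
Let $P\in\Zset[x_1^{\pm1},\dots,x_n^{\pm1}]$ be nonzero. Suppose that the exponent of $x_j$ changes by at most $\ell_j$ along each edge of its Newton polytope. Then $P=Q\prod_if_i(x^{\gamma_i})$ over $\Zset$, where the $f_i$ are one-variable polynomials and
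\[
\deg_{x_j}Q\leq\exp\big(C\,M(P)^C\big)\,\ell_j\qquad(1\leq j\leq n).
\]
\end{cor}

Another consequence is that, for almost all convex lattice polygons in a large square, every irreducible integer polynomial with that Newton polygon has large Mahler measure (Section \ref{sec:round}). These statements depend on the integrality of all the coefficients. They fail for tempered polynomials with coefficients in $\Zset[\frac12]$ (Section \ref{sec:rat}).

Theorem \ref{thm:main} is deduced from the following estimate, in which $\widehat U(\gamma)$ denotes a Fourier coefficient.

\begin{thm}\label{thm:maj}
Let $P\in\Zset[x_1^{\pm1},x_2^{\pm1}]$ have a two-dimensional Newton polygon $\Delta$ and no one-dimensional factor. There is a continuous real function $U\geq\log|P|$ on the unit torus such that
\[
\widehat U(0)\leq C\,m(P),\qquad\sum_{\gamma\in\Zset^2}|\gamma|_\Delta\,|\widehat U(\gamma)|^2\leq C\,m(P).
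\]
\end{thm}

We use several known ideas. The interpretation of $m(P)$ as an intersection number is due to Maillot \cite{M}. The comparison of two canonical measures on one variety goes back to Ullmo \cite{U} and Zhang \cite{Z}. On the projective line, quantitative comparisons in terms of energy appear in \cite{FRL,PST}. Outer functions attached to half-planes come from Helson and Lowdenslager \cite{HL}. The new steps are the choice of test functions in Section \ref{sec:maj} and the argument on vertices in Section \ref{sec:newton}.

\section{An inequality for the regulator}\label{sec:hodge}

In this section $P\in\Zset[x_1^{\pm1},x_2^{\pm1}]$ is irreducible and its Newton polygon $\Delta$ is two-dimensional. Let $X$ be the smooth projective model over $\Qset$ of the curve $P=0$. The Riemann surface $X(\Cset)$ need not be connected.

For a primitive vector $\xi\in\Zset^2$, the function $x^\xi$ is nonconstant on every component of $X(\Cset)$, and its degree is
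\[
d_\xi=\max_{\gamma\in\Delta-\Delta}\det(\xi,\gamma).
\]
Let $\nu_\xi$ be the pullback under $x^\xi$ of the Haar probability measure on the unit circle, divided by $d_\xi$. It is a probability measure on $X(\Cset)$. The regulator integral in (\ref{eq:den}) is a multiple of $\int\log^+|x_2|\dd\nu_{(1,0)}$. Our first goal is to show that $m(P)$ controls the distance between any two of these measures.

We use the arithmetic Hodge index theorem of Faltings and Hriljac \cite{F,H}, in the form given in \cite[Theorem 1.3]{YZ}. It states that an integrable adelic $\Qset$-line bundle $\overline{\mathcal M}$ of degree zero, on a smooth projective geometrically connected curve over a number field, satisfies $\overline{\mathcal M}^2\leq0$. We apply it to $X$ over its field of constants, without dividing intersection numbers by the degree of that field.

\begin{prop}\label{prop:hodge}
Let $\xi,\xi'$ be linearly independent primitive vectors, and let $\phi$ be a continuous real function on $X(\Cset)$ with square integrable gradient. Then
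\[
\left(\int\phi\dd\nu_\xi-\int\phi\dd\nu_{\xi'}\right)^2\leq\frac{|\det(\xi,\xi')|\,m(P)}{\pi\,d_\xi\,d_{\xi'}}\int_{X(\Cset)}|\nabla\phi|^2 .
\]
\end{prop}

\begin{pf}
Give $\mathcal O(1)$ on $\PP^1_\Zset$ the metric $\|s\|=|s|/\max(|t_0|,|t_1|)$, and let $\overline{\mathcal L}_\xi$ be its pullback under $x^\xi$. Then $\overline{\mathcal L}_\xi^{\,2}=0$, and the curvature of $\overline{\mathcal L}_\xi$ is $d_\xi\nu_\xi$.

Put $N=|\det(\xi,\xi')|$. The push-forward of $X$ under $(x^\xi,x^{\xi'})$ is the divisor of the polynomial $R$ defined by
\[
R(x^\xi,x^{\xi'})=\prod_\zeta P(\zeta x),
\]
where $\zeta$ runs over the $N$ solutions of $\zeta^\xi=\zeta^{\xi'}=1$. By Gauss's lemma $R$ is a primitive integer polynomial. The height of its divisor in $\PP^1\times\PP^1$, with respect to the two copies of $\mathcal O(1)$, is therefore $m(R)$; see \cite{M}. The projection formula gives
\[
\overline{\mathcal L}_\xi\cdot\overline{\mathcal L}_{\xi'}=m(R)=N\,m(P).
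\]

By approximation we may take $\phi$ smooth. Since both measures are invariant under complex conjugation, we may also take $\phi$ invariant. For real $t$, let $\overline{\mathcal M}$ be $\overline{\mathcal L}_\xi/d_\xi-\overline{\mathcal L}_{\xi'}/d_{\xi'}$ with its archimedean metric multiplied by $\e^{-t\phi}$. It has degree zero, so
\[
0\geq\overline{\mathcal M}^2=-\frac{2N\,m(P)}{d_\xi d_{\xi'}}+2t\int\phi\dd(\nu_\xi-\nu_{\xi'})-\frac{t^2}{2\pi}\int_{X(\Cset)}|\nabla\phi|^2 .
\]
This holds for every $t$, and the proposition follows.
\end{pf}

\section{The relation with Mahler measure}\label{sec:maj}

We now prove Theorem \ref{thm:maj}. Until the last step, $P$ is irreducible as in Section \ref{sec:hodge}. The constants implied by $\ll$ and $\asymp$ are absolute.

By John's theorem, after a linear change of coordinates of determinant one, $\Delta-\Delta$ lies between the discs of radii $D$ and $\sqrt2D$ about the origin, for some $D>0$. Thus
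\begin{equation}\label{eq:john}
\frac{|\gamma|}{\sqrt2D}\leq|\gamma|_\Delta\leq\frac{|\gamma|}{D},\qquad
D\leq w(\omega):=\max_{\gamma\in\Delta-\Delta}\gamma\cdot\omega\leq\sqrt2D
\end{equation}
for unit vectors $\omega$. The exponents now form a lattice $\Lambda$ of covolume one. We write $x^\gamma=\e^{\gamma\cdot(z+\ii\theta)}$, with $z\in\Rset^2$ and $\theta\in\TT=\Rset^2/2\pi\Lambda^*$. Integrals over $\TT$ are means.

Let $u(z,\theta)=\log|P(x)|$, and let $\widehat u(\gamma)$ be the Fourier coefficients of $u(0,\cdot)$. The Poisson operator $\Po_t$ multiplies Fourier coefficients by $\e^{-t|\gamma|}$. It is convolution on $\Rset^2$ with $p_t(\theta)=\frac{t}{2\pi}(t^2+|\theta|^2)^{-3/2}$.

\begin{lem}\label{lem:ker}
Let $\tau>0$, and let $\sigma$ be smooth on $\Rset^2\setminus\{0\}$ with
\[
|\partial^\alpha\sigma(\gamma)|\ll|\gamma|^{1-|\alpha|}\e^{-c\tau|\gamma|}\qquad(|\alpha|\leq4).
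\]
Then for every finite measure $f$ on $\TT$,
\[
\Big|\sum_{\gamma\neq0}\sigma(\gamma)\widehat f(\gamma)\e^{\ii\gamma\cdot\theta}\Big|\ll\tau^{-1}\big(\Po_\tau|f|\big)(\theta).
\]
\end{lem}

\begin{pf}
Cut $\sigma$ smoothly into pieces supported in $|\gamma|\asymp2^k$. Integration by parts bounds the inverse Fourier transform of such a piece by a constant times
\[
2^{3k}\e^{-c\tau2^k}\min\big(1,(2^k|\theta|)^{-4}\big).
\]
The sum over $k\in\Zset$ is $\ll(\tau+|\theta|)^{-3}\ll\tau^{-1}p_\tau(\theta)$.
\end{pf}

\subsection{A positive measure on the torus}

Let $\xi\in\Lambda$ be primitive and let $\omega$ be a unit vector perpendicular to $\xi$. We call such an $\omega$ \emph{rational}. Then $d_\xi=|\xi|\,w(\omega)$, and $z\in\Rset\omega$ on the support of $\nu_\xi$. We claim that
\begin{equation}\label{eq:four}
\int\e^{-|\gamma\cdot z|-\ii\gamma\cdot\theta}\dd\nu_\xi=-\frac{2|\gamma\cdot\omega|}{w(\omega)}\,\widehat u(\gamma)\qquad(\gamma\neq0).
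\end{equation}

To see this, complete $\xi$ to a basis $\xi,\xi^*$. Put $Y=x^{\xi^*}$ and $\gamma=j\xi+k\xi^*$, so that $|k|=|\xi|\,|\gamma\cdot\omega|$. If $k=0$, both sides vanish. If $k\neq0$, fix $x^\xi$ on the unit circle and factor $P$ as a polynomial in $Y$. A root $Y_l$ contributes
\[
-\frac{1}{2|k|}\,\e^{-|k\log|Y_l||-\ii k\arg Y_l}
\]
to the $k$th Fourier coefficient of $\log|P|$. We obtain (\ref{eq:four}) by summing over $l$ and integrating against $x^{-j\xi}$.

For fixed $z$, the function $\e^{-|\gamma\cdot z|}$ is the Fourier transform of a Cauchy distribution. So the right side of (\ref{eq:four}) gives the nonconstant Fourier coefficients of a probability measure on $\TT$. By continuity this holds for every unit vector $\omega$. Averaging over $\omega$ with weight $w(\omega)$, we obtain a probability measure $\beta$ with
\begin{equation}\label{eq:beta}
\widehat\beta(\gamma)=-\frac{|\gamma|}{L}\,\widehat u(\gamma)\qquad(\gamma\neq0).
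\end{equation}
Here $L$ is $\frac\pi4$ times the mean of $w$, so $L\asymp D$.

For $t>0$ define
\[
b_t=\Po_t\beta\geq0,\qquad\psi_t=\min(b_t,2)-1,
\]
and
\begin{equation}\label{eq:Phi}
\Phi(t)=\int_\TT\psi_t\,(b_t-1)=\int_\TT\psi_t^2+\int_\TT(b_t-2)_+ .
\end{equation}
The main estimate of this section is the following.

\begin{prop}\label{prop:Phi}
We have $L\int_0^\infty\Phi(t)\dd t\ll m(P)$.
\end{prop}

\subsection{The area of the curve}

In order to use Proposition \ref{prop:hodge}, we must bound integrals over the curve by integrals over $\TT$. Consider the area measure of $\{P=0,\ |z|\leq s\}$ for the flat metric in $(z,\theta)$, and let $\alpha_s$ be its projection to $\TT$.

\begin{lem}\label{lem:area}
For every $s>0$ we have $\Po_s\alpha_s\ll sL\,(1+b_s)$ on $\TT$.
\end{lem}

\begin{pf}
The function $u$ is subharmonic on $\Rset^4$, and its Laplacian is $2\pi$ times the area measure of the curve. Let $v(z,\cdot)=\Po_su(z,\cdot)$, and let $v^*(\theta)$ be the mean of $v$ over the ball of radius $4s$ about $(0,\theta)$.

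By Jensen's formula, $v^*(\theta)-v(0,\theta)$ is at least $cs^{-2}$ times the mass of the Laplacian of $v$ in the concentric ball of radius $2s$. Since $p_s(\cdot+h)\asymp p_s$ for $|h|\leq s$, this gives
\begin{equation}\label{eq:jensen}
\Po_s\alpha_s(\theta)\ll v^*(\theta)-v(0,\theta).
\end{equation}

Let $h_\Delta(z)=\max_{\gamma\in\Delta}\gamma\cdot z$. The function $\tau\mapsto\e^{-\tau h_\Delta(z)}P(\e^{\tau z+\ii\theta})$ is bounded and holomorphic for $\mathrm{Re}\,\tau\geq0$. Poisson's inequality at $\tau=1$ gives
\[
u(z,\theta)\leq h_\Delta(z)+\int_\Rset u(0,\theta+yz)\frac{\dd y}{\pi(1+y^2)} .
\]
The last integral multiplies $\widehat u(\gamma)$ by $\e^{-|\gamma\cdot z|}$. Also $h_\Delta(z)+h_\Delta(-z)\ll L|z|$.

Let $q(r)$ be the mean of $\e^{-r|y_1|}\cos(ry_2)$ over the ball $|y|\leq4$ in $\Rset^4$. Using (\ref{eq:beta}), we find
\[
v^*(\theta)-v(0,\theta)\leq CsL+sL\sum_{\gamma\neq0}f(s|\gamma|)\widehat\beta(\gamma)\e^{\ii\gamma\cdot\theta},
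\qquad f(r)=\e^{-r}\,\frac{1-q(r)}{r}.
\]
Each derivative of $q$ is bounded on $[0,\infty)$, and $q(0)=1$. Hence $f$ is smooth on $[0,\infty)$ and its derivatives decay exponentially. Write $f(r)=f(0)\e^{-r}+f_1(r)$. The first term contributes $f(0)(b_s-1)$ to the sum. Lemma \ref{lem:ker} applies to $\sigma(\gamma)=f_1(s|\gamma|)/s$ with $\tau=s$, and shows that the second term contributes $O(b_s)$. We conclude by (\ref{eq:jensen}).
\end{pf}

\subsection{The test functions}

We now prove Proposition \ref{prop:Phi}. Fix a compact interval $J\subset(0,\infty)$ and put
\[
A=L\int_J\Phi(t)\dd t,\qquad g=\int_J\Po_t\psi_t\dd t .
\]
It suffices to show that $A\ll m(P)$. The Fourier coefficients of $g$ decay exponentially. By (\ref{eq:beta}) and (\ref{eq:Phi}),
\begin{equation}\label{eq:A}
A=-\sum_{\gamma\neq0}|\gamma|\,\widehat g(\gamma)\,\overline{\widehat u(\gamma)} .
\end{equation}

Fix a finite smooth partition of unity $1=\sum_j\chi_j$ on $\Rset^2\setminus\{0\}$. We take each $\chi_j$ even, homogeneous of degree zero, and supported in a double cone of opening $10^\circ$. Choose a rational unit vector $\omega_j$ in this cone. Choose another one, $\omega'_j$, making an angle between $60^\circ$ and $80^\circ$ with every line of the cone. Let $\xi_j,\xi_j'$ be primitive vectors perpendicular to them. By (\ref{eq:john}), on the cone we have
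\[
\lambda_j(\gamma):=\frac{|\gamma\cdot\omega_j|}{w(\omega_j)}-\frac{|\gamma\cdot\omega'_j|}{w(\omega'_j)}
\geq\Big(\frac{\cos10^\circ}{\sqrt2}-\frac12\Big)\frac{|\gamma|}{D}\geq\frac{|\gamma|}{6D}.
\]
Thus $\rho_j(\gamma)=\chi_j(\gamma)|\gamma|/(L\lambda_j(\gamma))$ is smooth, even and homogeneous of degree zero. Its derivatives of order at most four are $O(1)$ on the unit circle.

Writing $z=z_1\omega_j+z_2\omega_j'$, we define
\[
\phi_j(z,\theta)=\sum_{\gamma\neq0}\rho_j(\gamma)\,\widehat g(\gamma)\,
\e^{-|z_1\gamma\cdot\omega_j|-|z_2\gamma\cdot\omega_j'|}\,\e^{\ii\gamma\cdot\theta}.
\]
This function is real and locally Lipschitz, and it tends to zero as $|z|\to\infty$. So it defines a continuous function on $X(\Cset)$. On the supports of $\nu_{\xi_j}$ and $\nu_{\xi'_j}$, the real exponential in the sum equals $\e^{-|\gamma\cdot z|}$. Therefore (\ref{eq:four}) and (\ref{eq:A}) give
\begin{equation}\label{eq:corr}
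\sum_j\int\phi_j\dd(\nu_{\xi_j}-\nu_{\xi'_j})
=-2\sum_j\sum_{\gamma\neq0}\rho_j(\gamma)\lambda_j(\gamma)\,\widehat g(\gamma)\overline{\widehat u(\gamma)}=\frac{2A}{L}.
\end{equation}

Next we show that
\begin{equation}\label{eq:dir}
\int_{X(\Cset)}|\nabla\phi_j|^2\ll A .
\end{equation}
The Dirichlet integral is conformally invariant, so we may use the metric induced by the flat one. We may also bound the gradient along the curve by the full gradient in $(z,\theta)$. The locus $z_1z_2=0$ has area zero on the curve and can be ignored.

Suppose that $s/2<|z|\leq s$. On the support of $\rho_j$, the function
\[
t|\gamma|+|z_1\gamma\cdot\omega_j|+|z_2\gamma\cdot\omega'_j|
\]
is smooth, homogeneous of degree one, and $\asymp(t+s)|\gamma|$. A derivative of $\phi_j$ in $z$ or $\theta$ introduces one more smooth factor, homogeneous of degree one in $\gamma$. Hence Lemma \ref{lem:ker} applies for each $t$, with $\tau=t+s$, and yields
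\[
|\nabla\phi_j(z,\cdot)|\ll\int_J\frac{\Po_{t+s}|\psi_t|}{t+s}\dd t .
\]
Since $\int_0^\infty t^{-1/2}(t+s)^{-1}\dd t=\pi s^{-1/2}$, the Cauchy--Schwarz inequality gives
\[
|\nabla\phi_j(z,\cdot)|^2\ll s^{-1/2}\int_J\frac{t^{1/2}}{t+s}\,\Po_{t+s}(\psi_t^2)\dd t .
\]

We integrate this against $\alpha_s$. By Lemma \ref{lem:area} and $|\psi_t|\leq1$,
\[
\int\Po_{t+s}(\psi_t^2)\dd\alpha_s\ll sL\int_\TT\psi_t^2\,(1+b_{t+s})
\leq sL\int_\TT\big(3\psi_t^2+(b_{t+s}-2)_+\big)\leq3sL\,\Phi(t).
\]
In the last step we used $(b_{t+s}-2)_+\leq\Po_s\big((b_t-2)_+\big)$, which holds by convexity. Summing over $s=2^k$, $k\in\Zset$, we obtain
\[
\int_{X(\Cset)}|\nabla\phi_j|^2\ll L\int_J\Phi(t)\sum_{s=2^k}\frac{(st)^{1/2}}{t+s}\dd t\ll A,
\]
which is (\ref{eq:dir}).

Finally, $|\det(\xi_j,\xi'_j)|/(d_{\xi_j}d_{\xi'_j})\leq D^{-2}$. Proposition \ref{prop:hodge}, together with (\ref{eq:corr}) and (\ref{eq:dir}), gives
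\[
\frac{A^2}{L^2}\ll\frac{m(P)\,A}{D^2}.
\]
Hence $A\ll m(P)$, and Proposition \ref{prop:Phi} is proved.

\subsection{The majorant}

By (\ref{eq:beta}) and a comparison of Fourier coefficients,
\[
u(0,\cdot)=m(P)-2L\int_0^\infty\Po_t(b_t-1)\dd t
\]
in $L^1(\TT)$. We define
\[
U=m(P)-2L\int_0^\infty\Po_t\psi_t\dd t=u(0,\cdot)+2L\int_0^\infty\Po_t\big((b_t-2)_+\big)\dd t .
\]
We have $|\psi_t|\leq1$, and $\sup|\psi_t|$ decays exponentially as $t\to\infty$. So the first integral converges uniformly and $U$ is continuous. The second expression shows that $\e^U\geq|P|$ almost everywhere, hence everywhere. It also shows that
\[
\widehat U(0)\leq m(P)+2L\int_0^\infty\Phi(t)\dd t\ll m(P).
\]

For $\gamma\neq0$ we have $\widehat U(\gamma)=-2L\int_0^\infty\e^{-t|\gamma|}\widehat\psi_t(\gamma)\dd t$. By Cauchy--Schwarz and Parseval,
\[
\sum_\gamma|\gamma|\,|\widehat U(\gamma)|^2\leq2L^2\int_0^\infty\!\!\int_\TT\psi_t^2\dd t\ll L\,m(P).
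\]
In view of (\ref{eq:john}), this proves Theorem \ref{thm:maj} for irreducible $P$.

In general, write $P=a\prod_iP_i$, where $a\in\Zset$ and each $P_i$ is irreducible with a two-dimensional polygon $\Delta_i$. Let $U_i$ be the majorant for $P_i$, and take $U=\log|a|+\sum_iU_i$. Since $\Delta=\sum_i\Delta_i$, we have $\sum_i|\gamma|_{\Delta_i}^{-1}\leq|\gamma|_\Delta^{-1}$. By Cauchy--Schwarz,
\[
|\gamma|_\Delta|\widehat U(\gamma)|^2\leq\sum_i|\gamma|_{\Delta_i}|\widehat U_i(\gamma)|^2 .
\]
Theorem \ref{thm:maj} now follows from $m(P)=\log|a|+\sum_im(P_i)$.

\section{Newton polygons}\label{sec:newton}

For $0<t<1$, let $N_\Delta(t)$ be the largest size of a set of vertices of $\Delta$ with $|v-v'|_\Delta>t$ for any two of its members. We will prove Theorem \ref{thm:main} in the form
\begin{equation}\label{eq:N}
\int_0^1N_\Delta(t)\dd t\leq C\,M(P)^C .
\end{equation}
This is sufficient, by the following observation.

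\begin{lem}
We have $\HH(\Delta)\ll\int_0^1N_\Delta(t)\dd t$.
\end{lem}

\begin{pf}
Choose coordinates as in (\ref{eq:john}), and a set of vertices realizing $N_\Delta(t)$. Every vertex is at $\Delta$-distance at most $t$ from this set. Orient the boundary, and mark on each edge $e$ an initial segment of $\Delta$-length $\min(|e|_\Delta,t)$. The marked segments lie in $N_\Delta(t)$ discs of radius $3tD$. The part of a convex curve inside a disc is no longer than the circumference of the disc. Hence
\[
\sum_e\min(|e|_\Delta,t)\ll t\,N_\Delta(t).
\]
Now divide by $t$ and integrate.
\end{pf}

\subsection{The case of two variables}

Let $n=2$ and let $\Delta$ be the Newton polygon of $P=\sum a_\gamma x^\gamma$. We use the coordinates of (\ref{eq:john}). Take $U$ from Theorem \ref{thm:maj}. After replacing it by a Fej\'er mean of high order and adding $1$, we may suppose that $U$ is a real trigonometric polynomial with
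\begin{equation}\label{eq:U}
|P|\leq\e^U,\qquad\kappa:=\e^{-\widehat U(0)}\gg M(P)^{-C},\qquad\sum_\gamma|\gamma|\,|\widehat U(\gamma)|^2\ll D\,m(P).
\end{equation}

For each vertex $v$, choose a unit vector $r_v$ such that $v$ is the only point of $\Delta$ minimizing $\gamma\cdot r_v$. We also require that $r_v$ is not perpendicular to any nonzero lattice vector. The vectors $r_v$ have the same cyclic order as the vertices. Define
\[
U_v=-\ii\sum_{\gamma\neq0}\mathrm{sgn}(\gamma\cdot r_v)\,\widehat U(\gamma)\e^{\ii\gamma\cdot\theta},
\qquad E_v=\exp\big(\ii v\cdot\theta+\ii U_v\big).
\]
The function $U_v$ is real, so $|E_v|=1$. On the torus,
\[
P\e^{-U}\overline{E_v}=\kappa\,x^{-v}P\cdot\exp\Big(-2\sum_{\gamma\cdot r_v>0}\widehat U(\gamma)x^\gamma\Big).
\]
In both factors on the right, every nonconstant term has its exponent in the half-plane $\gamma\cdot r_v>0$. Therefore
\begin{equation}\label{eq:vertex}
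\Big|\int_\TT P\e^{-U}\overline{E_v}\Big|=\kappa\,|a_v|\geq\kappa .
\end{equation}
Thus all the $E_v$ correlate with a single function of modulus at most $1$. We will see that this forces many of them to correlate with each other, and that each such pair uses up part of the last sum in (\ref{eq:U}).

Let $k=\lceil2\kappa^{-2}\rceil$ and take any $k$ vertices. By (\ref{eq:vertex}), there are numbers $\epsilon_v$ of modulus one with $\|\sum\epsilon_vE_v\|_2\geq k\kappa$. On expanding the square, we find two distinct vertices $v,v'$ among them with $|\int_\TT E_v\overline{E_{v'}}|\geq\kappa^2/2$. In other words, if $\varphi=U_v-U_{v'}$, then the Fourier coefficient of $\e^{\ii\varphi}$ at $v'-v$ has modulus at least $\kappa^2/2$.

Suppose in addition that $|v-v'|\geq tD$. For every $h\in\Rset^2$,
\[
\|\e^{\ii\varphi(\cdot+h)}-\e^{\ii\varphi}\|_2^2\leq\|\varphi(\cdot+h)-\varphi\|_2^2 .
\]
Average over a centered Gaussian $h$ with variance $(tD)^{-2}$ in each coordinate, and apply Parseval to both sides. The frequency $\gamma$ receives the weight $2-2\exp(-|\gamma|^2/2t^2D^2)$. Keeping only the frequency $v'-v$ on the left, we obtain
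\begin{equation}\label{eq:pair}
\kappa^4\ll\sum_{(\gamma\cdot r_v)(\gamma\cdot r_{v'})<0}|\widehat U(\gamma)|^2\min\Big(1,\frac{|\gamma|^2}{t^2D^2}\Big).
\end{equation}

Now take a set of vertices realizing $N_\Delta(t)$. By (\ref{eq:john}), their Euclidean distances exceed $tD$. Form $\lfloor N_\Delta(t)/k\rfloor$ disjoint blocks of $k$ consecutive members, and choose a pair as above in each block. The vectors $r_v$ of different blocks lie in disjoint arcs of the unit circle. If $\gamma$ occurs in (\ref{eq:pair}) for some block, the arc of that block contains one of the two unit vectors perpendicular to $\gamma$. So each $\gamma$ occurs at most twice, and
\[
\Big\lfloor\frac{N_\Delta(t)}{k}\Big\rfloor\kappa^4\ll\sum_\gamma|\widehat U(\gamma)|^2\min\Big(1,\frac{|\gamma|^2}{t^2D^2}\Big).
\]
The integral of the minimum over $t>0$ is $2|\gamma|/D$. By (\ref{eq:U}),
\[
\int_0^1N_\Delta(t)\dd t\ll k\big(1+\kappa^{-4}m(P)\big)\ll M(P)^C .
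\]
This proves (\ref{eq:N}) in two variables.

\subsection{The case of more variables}

We use monomial substitutions, as in \cite{B2,La}. For a $2\times n$ integer matrix $B$, put $P_B=\sum a_\gamma y^{B\gamma}$, where $y=(y_1,y_2)$.

\begin{lem}\label{lem:sub}
Let $n\geq2$, let $P\in\Qset[x_1^{\pm1},\dots,x_n^{\pm1}]$ be nonzero with no one-dimensional factor, and let $B:\Rset^n\to\Rset^2$ be linear. There are integer matrices $B_i$ and positive integers $N_i$ with $B_i/N_i\to B$ such that $B_i$ is injective on the support of $P$, the polynomial $P_{B_i}$ has no one-dimensional factor, and $\limsup m(P_{B_i})\leq m(P)$.
\end{lem}

\begin{pf}
Choose a rational matrix $B_i/N_i$ within $1/i$ of $B$ that maps any two independent integer vectors of length at most $i$ to independent vectors. This excludes only finitely many hypersurfaces. The kernel of $B_i$ then contains no nonzero integer vector of length at most $i$. Hence the images of the Haar measure of the two-dimensional torus converge weakly to the Haar measure of the $n$-dimensional one. The last assertion follows because $\log|P|$ is upper semicontinuous.

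We keep only those $i$ that exceed the diameter of the support of $P$. Then $B_i$ is injective on the support. Suppose that a one-dimensional polynomial $f(y^\xi)$ divides $P_{B_i}$. Group the terms of $P_{B_i}$ along the lines parallel to $\xi$. Every group is divisible by $f(y^\xi)$, so it has at least two terms. By the choice of $B_i$, the differences of exponents of $P$ within the groups are all multiples of a single primitive $\eta\in\Zset^n$. Thus $P=\sum_jx^{\gamma_j}f_j(x^\eta)$, where the $f_j$ have a common nonzero root. This gives a one-dimensional factor of $P$, a contradiction.
\end{pf}

Let $\Delta$ be the image of the Newton polytope of $P$ under $B$, and let $\Delta_i$ be its image under $B_i/N_i$. Then $N_i\Delta_i$ is the Newton polygon of $P_{B_i}$. The polygons $\Delta_i$ converge to $\Delta$, and every vertex of $\Delta$ is a limit of vertices of $\Delta_i$. So $N_\Delta(t)\leq\liminf N_{\Delta_i}(t)$ for each $t$. Fatou's lemma and the two-variable case now give (\ref{eq:N}). This completes the proof of Theorem \ref{thm:main}.

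\subsection{Proof of Corollary \ref{cor:kron}}

Let $Q$ be obtained from $P$ by removing its one-dimensional irreducible factors. Then $m(Q)\leq m(P)$. The Newton polytope of $Q$ is a Minkowski summand of that of $P$. Each of its edges is therefore parallel to, and no longer than, an edge of the polytope of $P$.

Suppose that $W=\deg_{x_j}Q>0$. Map the polytope of $Q$ to the plane by the $j$th coordinate and a generic linear form. The image is a polygon $\Delta$, and each nonvertical edge $e=(e_1,e_2)$ of $\Delta$ is the image of an edge. Thus
\[
|e_1|\leq\ell_j,\qquad|e_1|\leq W|e|_\Delta,\qquad\sum_e|e_1|=2W .
\]
Take $\delta=\exp(-1-\HH(\Delta))$. The edges with $|e|_\Delta\leq\delta$ contribute at most $W$ to the last sum, and there are at most $5/\delta$ other edges. Hence $W\leq5\ell_j/\delta$, and we conclude by Theorem \ref{thm:main}.

\section{Examples}

\subsection{Round polygons}\label{sec:round}

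Let $P$ be an irreducible integer polynomial with Newton polygon $\Delta$. If $|e|_\Delta\leq\delta<1$ for every edge, then $\HH(\Delta)\geq2\log(1/\delta)$. Theorem \ref{thm:main} gives
\begin{equation}\label{eq:round}
m(P)\geq c\log\log\frac1\delta-C .
\end{equation}

For instance, let $\Delta$ be the convex hull of the lattice points in a disc of large radius $R$. It contains the concentric disc of radius $R-2$, so its edges have length at most $4\sqrt R$. Then $m(P)\geq c\log\log R-C$, whatever the coefficients of $P$ are.

Polygons with short edges are the typical ones. B\'ar\'any \cite{Ba} proved that, as $N\to\infty$, almost all convex lattice polygons in $[-N,N]^2$ approach a fixed convex body after scaling by $1/N$. That body is bounded by four parabolic arcs, so it is strictly convex. Hence $\max_e|e|_\Delta\to0$ for almost all these polygons. By (\ref{eq:round}), for each fixed $H$, the proportion of them that are Newton polygons of an irreducible integer polynomial with $m(P)\leq H$ tends to zero.

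\subsection{Sums of monomials}

Let $k$ be odd and let $\Delta$ be a lattice $k$-gon close to a large regular one, with no two edges parallel. The sum $P$ of the $k$ vertex monomials has no one-dimensional factor, since such a factor produces two parallel edges. By Parseval, $M(P)\leq\sqrt k$.

So the infimum of the measures of integer polynomials with polygon $\Delta$ and no one-dimensional factor lies between $c\log\log k-C$ and $\frac12\log k$. The products $\prod_j(1+x^{\gamma_j})$ have measure zero, and they show that one-dimensional factors must be excluded in Theorem \ref{thm:main}.

\subsection{An example with rational coefficients}\label{sec:rat}

Section \ref{sec:newton} uses the integrality of $P$ only at the vertices. We now show that its use in Proposition \ref{prop:hodge} cannot be replaced by a condition on the boundary of the polygon.

Let $k\geq3$. For $\epsilon\in\{0,1\}^k$ put $\epsilon_{k+1}=1-\epsilon_1$, and let $\iota(\epsilon)$ be the number of $j\leq k$ with $\epsilon_j\neq\epsilon_{j+1}$. Consider
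\[
F=\sum_\epsilon2^{1-\iota(\epsilon)}x^\epsilon=2(\Pi_{12}+\Pi_{21}),\qquad
\Pi=\prod_{j=1}^k\begin{pmatrix}1&1/2\\x_j/2&x_j\end{pmatrix}.
\]
This is the partition function of an antiperiodic Ising chain.

The $j$th matrix sends a row $(p,q)$ to a row $(p',q')$ with $|p'|^2-|q'|^2=\frac34(|p|^2-|x_jq|^2)$. So $|\Pi_{12}|<|\Pi_{11}|$ on the closed unit polydisc. In particular $\Pi_{11}$ has no zeros there, and $m(\Pi_{11})=\log|\Pi_{11}(0)|=0$. Since $\Pi_{21}(x)=x_1\cdots x_k\Pi_{12}(x^{-1})$, we have $|\Pi_{21}|=|\Pi_{12}|$ on the torus. It follows that $M(F)\leq4$.

The Newton polytope of $F$ is a cube, so a one-dimensional factor would be a polynomial in a single $x_j$. Among the edge polynomials in that direction are monomial multiples of $1+x_j$ and of $4+x_j$. Hence there is no such factor.

Apply Lemma \ref{lem:sub} to the map sending the $j$th basis vector to $(\cos\frac{\pi j}{k},\sin\frac{\pi j}{k})$. The image of the cube is a regular $2k$-gon, whose vertices come from the $\epsilon$ with $\iota(\epsilon)=1$. We obtain two-variable polynomials over $\Zset[\frac12]$ with no one-dimensional factor, with $M<5$, and with entropy $\gg\log k$. Their vertex coefficients are $1$, and their edge polynomials have the form $1+y^\gamma$. Thus they are tempered in the sense of \cite{RV}.

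\section{Generalized Mahler measure and small multiples}

We close with two more applications of Theorem \ref{thm:maj}. In this section $P$, $\Delta$ and $U$ are as in that theorem, and we use the original coordinates.

\subsection{Translates of a polynomial}

The generalized Mahler measure $m(f_0,\dots,f_r)$ of Gon and Oyanagi \cite{GO} is the mean of $\max_j\log|f_j|$ on the torus. Lal\'{\i}n \cite{L} studied it for copies of a fixed polynomial in independent variables. For translates of a fixed polynomial we have the following uniform bound. Write $w(h)=\max_{\gamma\in\Delta-\Delta}\gamma\cdot h$.

\begin{prop}
For $h_1,\dots,h_r\in\Rset^2$,
\[
m\big(P(x),P(\e^{\ii h_1}x),\dots,P(\e^{\ii h_r}x)\big)\leq C\,m(P)+C\Big(m(P)\sum_{j=1}^rw(h_j)\Big)^{1/2}.
\]
\end{prop}

\begin{pf}
The integrand is at most $U+\big(\sum_j|U(\cdot+h_j)-U|^2\big)^{1/2}$. We have $|\e^{\ii\gamma\cdot h}-1|^2\leq2|\gamma\cdot h|\leq2|\gamma|_\Delta w(h)$. By Parseval, $\|U(\cdot+h)-U\|_2^2\ll m(P)w(h)$. The result follows by Cauchy--Schwarz.
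\end{pf}

\subsection{Multiples with small coefficients}

For a polynomial of degree $d$, the usual application of Siegel's lemma gives a multiple of degree less than $2d$ with a bound on the coefficients that involves a power of $d$. In our situation that power can be removed.

\begin{prop}
Let $d=\deg_{x_2}P$. Then $P$ has a nonzero multiple in $\Zset[x_1^{\pm1},x_2^{\pm1}]$, of degree less than $2d$ in $x_2$, whose coefficients are at most $M(P)^C$ in absolute value.
\end{prop}

\begin{pf}
Fix $\epsilon>0$. By taking a Fej\'er mean and increasing $\widehat U(0)$ by $\epsilon$, we may suppose that $U$ is a trigonometric polynomial. The polynomials $x_1^ix_2^jP$ with $0\leq i<N$ and $0\leq j<d$ span a lattice of rank $Nd$. Its Gram determinant is at most the determinant $G_N$ of the corresponding block Toeplitz matrix with symbol $\e^{2U}$.

Let $T_d(\e^f)$ be the $d\times d$ Toeplitz determinant of $\e^f$, for a smooth real function $f$ on the circle. By Szeg\H{o}'s theorems \cite{Si}, the numbers $\log T_d(\e^f)-d\widehat f(0)$ increase with $d$ to $\sum_{k\geq1}k|\widehat f(k)|^2$. The matrix form of the first Szeg\H{o} theorem then gives
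\[
\lim_{N\to\infty}\frac{\log G_N}{N}=\frac1{2\pi}\int_0^{2\pi}\log T_d\big(\e^{2U(\theta_1,\cdot)}\big)\dd\theta_1
\leq2d\,\widehat U(0)+2\sum_\gamma|\gamma_2|\,|\widehat U(\gamma)|^2 .
\]
Since $|\gamma_2|\leq d|\gamma|_\Delta$, the right side is at most $2d\,(C\,m(P)+\epsilon)$.

By Vaaler's theorem \cite{V}, every central section of the unit cube has volume at least one. By Minkowski's theorem, our lattice therefore contains a nonzero polynomial with coefficients at most $G_N^{1/2Nd}$. The coefficients are integers, so we may let $N\to\infty$ and $\epsilon\to0$.
\end{pf}

\end{document}
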